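# A Planar Normal Form for the Onset and Arrest of Collapse in the Nonlinear Schrödinger Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Near its critical power, the nonlinear Schrödinger equation is expected to reduce to an ordinary differential equation for the blowup rate, containing an exponentially small radiation term. We prove such a reduction for open sets of radial solutions in one, two and three dimensions, uniformly on both sides of the critical power. The normal form is planar, and has both the soliton and the collapsing state as equilibria. Its radiation term is given in closed form and holds with exponentially small *relative* error. Above criticality we follow solutions from the vicinity of the soliton to self-similar blowup, and determine the rate beyond all algebraic orders. Below criticality we prove that collapse is arrested, and find the sharp law for the smallest width reached. In dimensions two and three the proof uses the published, numerically assisted verification of the Merle–Raphaël spectral property.

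---

*Introduction.* Intense light beams, plasma waves and attractive condensates can all focus until their envelope description breaks down. The common model [1] is the nonlinear Schrödinger (NLS) equation

$$i\psi_t+\Delta\psi+|\psi|^{2\sigma}\psi=0 \quad\text{in }\mathbb R^d. \tag{1}$$

Its behavior changes with the sign of $s=d/2-1/\sigma$. Blowup is impossible for $s<0$, stable blowup follows the log-log law at $s=0$, and it is self-similar for small $s>0$.

Let $L$ be the width of the wave, $d\tau=dt/L^2$, and $G\approx-L_\tau/L$ the blowup rate. Using exponential asymptotics, Chapman, Kavousanakis, Kevrekidis and Kevrekidis [2] described this transition by

$$2c_0G_\tau=b_0s-A_d^2\,\frac{e^{-\pi/G}}{G}, \tag{2}$$

with constants determined by the ground state. Their derivation is formal, as are the earlier theories of the log-log law [3], of adiabatic modulation [4], and of its corrections [5].

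On the rigorous side, the log-log law was proved by Perelman [6] and by Merle and Raphaël [7,8]; see [9] for a recent universal bound. Merle, Raphaël and Szeftel [10] constructed stable self-similar collapse for small $s>0$. Their differential inequalities identify the last term of (2) only as $e^{-(\pi+o(1))/G}$. Bahri, Martel and Raphaël [11] built the steady profile and proved the steady version of (2) to leading order, and Li [12] analyzed its spectrum and stability. Reductions near a change of soliton stability have also been justified in settings without collapse [13]. We know of no published proof of (2) as an evolution law across the bifurcation.

Moreover, (2) is incomplete: for $s\neq0$ it has no equilibrium at $G=0$, although the soliton is stationary. The missing variable is the rescaled energy $H$. At leading order, the system that we justify is

$$2c_0G_\tau=b_0s-2H-A_d^2\,\frac{e^{-\pi/G}}{G},\qquad H_\tau=-2(1-s)GH, \tag{3}$$

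where the exponential term is dropped for $G\le0$. Two-variable systems of this kind appear formally in [4]. Our main results are:

- The algebraic part of (3) holds *to every order*, uniformly for small $s$ of either sign, including the passage through $G=0$.
- After a transient, the radiation law holds with *relative error* $e^{-2/(5G)}+|s|^{1/2}$.
- For $s>0$, solutions leaving the soliton collapse at a rate determined up to $O(s^{1/8})$. The rate itself is of size $1/|\log s|$.
- For $s<0$, collapse is *arrested* at a width with $\log(1/L_{\min})\sim\pi^2c_0/(b_0|s|\log^2|s|)$.

The proof adapts the energy–mass–virial functional and the outgoing radiation of [7,8,10]. Slowly varying profiles in the style of our near-field correction go back to [10,15]. The additional step is a pointwise-in-time estimate showing that the remainder is exponentially smaller than the radiation itself.

*Problem Formulation & Asymptotic Analysis.* Let $d\in\{1,2,3\}$. All functions are radial (even if $d=1$). Integrals carry the measure $\xi^{d-1}d\xi$, $\langle u,v\rangle=\mathrm{Re}\int u\bar v$, and $\langle\xi\rangle=(1+\xi^2)^{1/2}$. Put

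$$p=2\sigma+1,\quad f(z)=|z|^{p-1}z,\quad E(v)=\int\frac{|v_\xi|^2}{2}-\frac{|v|^{p+1}}{p+1},\quad \Lambda=\frac d2+\xi\partial_\xi,\quad \Lambda_s=\Lambda-s .$$

A subscript $c$ refers to $s=0$. For small $s$ we have $p\ge2.3$, so $f''$ is locally Hölder of order $0.3$. We use the norms $\|z\|_*=\|z_\xi\|_2+\|z\|_3$ and $\|z\|_\sharp=\|z\|_*+\|z\|_\infty$. Exponents denoted by $C$ may change from line to line, but depend only on $d$.

Write $\psi=L^{-1/\sigma}e^{i\theta}v(r/L,\tau)$, $g=-L_\tau/L$ and $\omega=\theta_\tau$. With $E'(v)=-\Delta v-f(v)$, Eq. (1) and energy conservation become

$$v_\tau=-iE'(v)-i\omega v-g\Lambda_sv,\qquad H:=E(v)=L^{2-2s}E(\psi),\qquad H_\tau=-2(1-s)gH. \tag{4}$$

Let $Q\sim A_d\xi^{(1-d)/2}e^{-\xi}$ be the critical ground state, $b_0=\int Q^2$ and $c_0=\frac18\int\xi^2Q^2$. Put $L_+=1-\Delta-p_cQ^{p_c-1}$ and $L_-=1-\Delta-Q^{p_c-1}$. Then $L_+\Lambda Q=-2Q$ and $L_-(\xi^2Q)=-4\Lambda Q$.

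We quote the following facts. On radial functions $L_+$ is invertible and $\ker L_-=\mathbb RQ$ [16]. If $\epsilon=\epsilon_1+i\epsilon_2$ is orthogonal to $Q$, $\Lambda Q$, $i\Lambda Q$ and $i\Lambda^2Q$, then

$$\langle L_+\epsilon_1,\epsilon_1\rangle+\langle L_-\epsilon_2,\epsilon_2\rangle\ge c\|\epsilon\|_{H^1}^2, \tag{5}$$

$$\mathcal V(\epsilon):=\int|\epsilon_\xi|^2+\frac2d\,Q^{4/d-1}\xi Q_\xi\,(p_c\epsilon_1^2+\epsilon_2^2)\ \ge\ c\int|\epsilon_\xi|^2+e^{-\xi}|\epsilon|^2. \tag{6}$$

Inequality (5) follows from [16]. Inequality (6) is the spectral property, proved in [7] for $d=1$ and with numerical assistance in [17] for $d=2,3$.

**Near Field.** Let $G>0$ be small and $\rho=G\xi$. Removing the chirp $e^{-iG\xi^2/4}$ produces the potential $\rho^2/4$, which we modify before its turning point, as in [6]. Fix a smooth nondecreasing $w(\rho)$, equal to $\rho^2/4$ for $\rho\le1.9$ and to a constant less than $1$ for $\rho\ge2$. Put $S(\rho)=\int_0^\rho\sqrt{1-w}$. Then $S(1)<1$ and $S(1.9)>1.54$. Consider

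$$\mathcal AR=R^{p_c},\qquad \mathcal A=1-\Delta-w(G\xi). \tag{7}$$

Let $X$ be the space of continuous functions with norm $\sup e^{c\xi}|\cdot|$, with $c$ small. By the maximum principle, $\mathcal A^{-1}$ is bounded on $X$ uniformly in $G$. The map $R\mapsto R-\mathcal A^{-1}|R|^{p_c}$ is $O(G^2)$ at $Q$, and its derivative there converges in norm to the invertible operator $(1-\Delta)^{-1}L_+$. Contraction gives a locally unique positive solution $R$, which is $C^1$ in $G$.

Let $j$ be the regular solution of $\mathcal Aj=0$ with $j(0)=1$. Since $1-w$ is bounded below, the Liouville–Green theorem [18] gives

$$j\asymp\langle\xi\rangle^{\frac{1-d}2}e^{S(\rho)/G},\qquad R+|R_\xi|\lesssim\langle\xi\rangle^{\frac{1-d}2}e^{-S(\rho)/G}. \tag{8}$$

Let $\mathcal Y$ be the class of smooth functions each of whose derivatives is bounded by a polynomial times $Q$. It is preserved by $L_+^{-1}$, and by $L_-^{-1}$ on $Q^\perp$. Substituting $\sum G^{2n}V_n$ with $V_0=Q$ into (7) gives $L_+V_1=\xi^2Q/4$, hence $\langle V_1,Q\rangle=c_0$, and successively all $V_n\in\mathcal Y$.

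A truncated series of this type stays within $Q/2$ of $Q$ up to a radius that is a negative power of the small parameter. Inside that radius Taylor's formula applies to the nonlinearity, and outside it every term is $O(G^\infty)$. The truncations therefore solve (7) to arbitrary order in $X$. By uniform invertibility, the series is asymptotic to $R$, and may be differentiated once in $G$ and twice in $\xi$. Define

$$M(G)=\int R^2\sim b_0+2c_0G^2+\cdots,\qquad \alpha(G)=\int jR^{p_c}. \tag{9}$$

Iterating the Volterra equation for $j$ expands it in powers of $G^2$, with remainders bounded by polynomials times $e^\xi$. Since $p_c-1>1$, (8) shows that $\alpha$ also has an asymptotic series in $G^2$. Variation of constants gives $|\partial_Gj|\lesssim G\langle\xi\rangle^4j$, so $\alpha'=O(G)$.

**Far Field.** The equation $\Delta u-u+\rho^2u/4=0$ has the outgoing solution $u=e^{iG\xi^2/4}\phi$, where

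$$\phi=\frac{(-iG/2)^{d/2-1}}{2\Gamma(d/2)}\int_0^{i\infty}t^{\frac d4-1}(1+t)^{\frac d4-1}\exp\Big[\frac{i}{2G}\Big(\rho^2t+\log\frac t{1+t}\Big)\Big]dt. \tag{10}$$

The integral is $\Gamma(a)\mathrm U(a,d/2,z)$, with $\mathrm U$ the Tricomi function [18], $a=d/4+i/(2G)$ and $z=-iG\xi^2/2$. Its small-$z$ behavior gives $\xi^{d-1}u_\xi\to-1$. Hence $\xi^{d-1}(j_\xi u-ju_\xi)=1$ for $\rho\le1.9$.

The flux $\xi^{d-1}\mathrm{Im}(\bar uu_\xi)$ is constant. Evaluating it at infinity, where $\mathrm U\sim z^{-a}$, shows that $\alpha u$ carries the flux

$$\Phi(G)=\frac{(G/2)^{d/2-1}}{4\Gamma(d/2)^2}\,\Big|\Gamma\Big(\frac d4+\frac i{2G}\Big)\Big|^2e^{-\pi/(2G)}\,\alpha(G)^2. \tag{11}$$

The Green's function of $1-\Delta$ gives $A_d^2=2^{1-d}\pi\alpha(0)^2/\Gamma(d/2)^2$. Stirling's series then yields

$$\Phi\sim A_d^2e^{-\pi/G}(1+a_1G^2+a_2G^4+\cdots),\qquad \Phi'/\Phi=\pi G^{-2}+O(1). \tag{12}$$

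**Turning Point.** Put $S_0(\rho)=\int_0^{\min(\rho,2)}\sqrt{1-x^2/4}\,dx$, so that $S_0=\pi/2$ for $\rho\ge2$. We claim that for $\rho\ge1$, $k\le3$ and $l\le1$,

$$|(\xi\partial_\xi)^k\partial_G^l\phi|\le G^{-C}\rho^{-d/2}(1+\log\rho)^l\,e^{-S_0(\rho)/G}. \tag{13}$$

Deform the path in (10) to $0\to-\frac12+iG\to-\frac12+i\infty$.

On the first leg, $t=x(-\frac12+iG)$ with $0\le x\le1$, and the exponential is $O(e^{-\pi/(2G)}e^{-\rho^2x/2})$. Integration against $x^{d/4-1}$ gives the factor $\rho^{-d/2}$.

On the second leg, $t=-\frac12+iy$, and the exponential has modulus

$$\exp\big[-(\rho^2y+\pi-2\arctan2y)/(2G)\big].$$

The minimum of the bracket over $y\ge0$ is $2S_0(\rho)$. The bracket also exceeds $y$, and for $\rho\ge3$ it exceeds $\pi+\rho^2y/2$.

Derivatives only insert factors $\rho^2t$, $\log\frac t{1+t}$ and powers of $1/G$. This proves (13).

**Matching.** Let $D=R-\alpha u$. For $\rho\le1.9$ the Wronskian identities give

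$$(D/j)_\xi=\xi^{1-d}j^{-2}\int_\xi^\infty jR^{p_c}.$$

Integrating inward from $\rho=1.9$ and using (8) and (13), we find

$$|D|\le G^{-C}\big(e^{-p_cS/G}+e^{(S-2S(1.9))/G}\big).$$

Thus $D$ is $O(G^{-C}e^{-2/G})$ where $1\le S\le1.05$. By the differential equations, so are its first two derivatives.

Choose a smooth cutoff $\chi(\rho)$, equal to $1$ for $S\le1$ and to $0$ for $S\ge1.05$. Set

$$\Psi^0_G=e^{-iG\xi^2/4}\,[\chi R+(1-\chi)\alpha u].$$

We claim that

$$\|E_c'(\Psi^0_G)+\Psi^0_G-iG\Lambda\Psi^0_G\|_\sharp+|E_c(\Psi^0_G)|\le G^{-C}e^{-2/G}. \tag{14}$$

The residual equals $e^{-iG\xi^2/4}(\chi R^{p_c}-[\Delta,\chi]D)-f_c(\Psi_G^0)$. It vanishes for $S\le1$, and elsewhere the bound follows from the estimates above, because $p_c>2$.

For the energy, put $Z_R=e^{-iG\xi^2/4}R$. The functions $\Psi^0_G$ and $Z_R$ differ only where both are $O(G^{-C}e^{-1/G})$, so their energies differ by $O(G^{-C}e^{-2/G})$. Finally,

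$$2E_c(Z_R)=\langle E_c'(Z_R)+Z_R-iG\Lambda Z_R,\Lambda Z_R\rangle,$$

and the integrand is supported in $\rho\ge1.9$. This proves (14).

The difference $\Psi^0_G-Z_R$, and its images under $\Lambda$ and $\partial_G$, are $O(G^\infty)$ in $\|\cdot\|_\sharp$. Setting $\Psi^0_0=Q$ and $\Psi^0_{-G}=\overline{\Psi^0_G}$ therefore gives a $C^1$ family.

**Correction to the Near Field.** We now include $s$ and $H$. Seek a formal solution $U=e^{-iG\xi^2/4}V$ of (4), with $g=G$, $\omega=1$, $G_\tau=\beta-G^2$ and $\beta_\tau=B(G,\beta,s)$. The equation is

$$i\big[(\beta-G^2)\partial_G+B\partial_\beta\big]V+\Delta V-V+\tfrac14\beta\xi^2V+f(V)-isGV=0 .$$

Give $G$ weight $1$, and give $\beta$, $s$, $H$ weight $2$. Start from $V^{(0)}=Q$, with $B$ of weight at least $3$. At weight $n$ we obtain

$$L_+\mathrm{Re}\,V^{(n)}=\cdots,\qquad L_-\mathrm{Im}\,V^{(n)}=B^{(n)}V_1+\cdots,$$

where the dots involve only lower weights. Since $\langle V_1,Q\rangle=c_0\ne0$, exactly one choice of $B^{(n)}$ makes the second equation solvable. With the normalization $\mathrm{Im}\,V\perp Q$, all coefficients are determined and lie in $\mathcal Y$. In particular $B^{(3)}=b_0sG/c_0$. At $s=0$ the solution is $V=\sum\beta^nV_n$, $B=0$.

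The formal series $H=E(U)$ obeys the last identity in (4). At weight $3$ this identity gives $H=c_0(G^2-\beta)+b_0s/2+\cdots$. It also forces $H=0$ at the stationary points $s=0$, $\beta=G^2$. We may therefore eliminate $\beta$ in favor of $H$.

Truncate at weight $n$, and call the results $U_n(G,H,s)$ and $\mathcal P=\beta-G^2$. With $h=(G^2+|s|)^{1/2}$ and $|H|\lesssim h^2$,

$$2c_0\mathcal P(G,H,s)=b_0s-2H+O\big(h(|s|+|H|)\big). \tag{15}$$

Our profile, its model time derivative and its residual are

$$\Psi=\Psi^0_G+U_n(G,H,s)-U_n(G,0,0),\qquad \dot\Psi=\mathcal P\partial_G\Psi-2(1-s)GH\partial_H\Psi,$$

$$\mathcal R=E'(\Psi)+\Psi-iG\Lambda_s\Psi-i\dot\Psi .$$

Given $N$, fix $n$ large and put $\delta=\min\{h^N,\ e^{-2/|G|}+|s|+|H|\}$. The profile has three properties.

**(P1)** The difference $\Psi-U_n$, and its images under $\Lambda$ and $\partial_G$, are $O(h^N)$ in $\|\cdot\|_\sharp$. This follows from the expansion of $R$.

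**(P2)** $\|\mathcal R\|_\sharp+|E(\Psi)-H|\le h^{-C}\delta$. The bound by $h^N$ follows from (P1), (14) and Taylor's formula for $U_n$. The other bound follows from (14), since $\Psi-\Psi^0_G$ and $\mathcal P$ are $O(|s|+|H|)$.

**(P3)** $\int_{\xi\ge5/h}|z|^{p+1}\le h^{-C}\delta^2$ for $z=\Psi,\Lambda\Psi,\partial_G\Psi,\partial_H\Psi$, and for any fixed $z\in\mathcal Y$. If $h\le\frac53|G|$, the region lies in $|G|\xi\ge3$, and we use (13) with $(p+1)\pi/2>4$. Otherwise $\delta\gtrsim h^N$, while the integral is $O(h^\infty)$.

**The Normal Form.** We call $\{G\le\varkappa\sqrt{|s|}\}$ the *soliton window*.

**Theorem.** *There are $\varkappa,K,N_0$, depending only on $d$, with the following property. Let $N\ge N_0$ and $T_0\ge1$. Take $G_1>0$, and then $s_1>0$, sufficiently small. Suppose that*

$$|s|\le s_1,\qquad 0\le G_{\rm in}\le G_1,\qquad h_{\rm in}=(G_{\rm in}^2+|s|)^{1/2}>0,\qquad |H_{\rm in}|\le b_0|s|+G_{\rm in}^{10},$$

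*and that the radial datum $\psi_0\in H^1$ satisfies $\|\psi_0-\Psi(G_{\rm in},H_{\rm in},s)\|_*<h_{\rm in}^N$.*

*Then there are $C^1$ functions $L,\theta,G$ on $[0,\tau_+)$, with $(L,G,H)(0)=(1,G_{\rm in},H_{\rm in})+O(h_{\rm in}^{N-C})$, for which (i) and (ii) below hold. Here $\tau_+\le\infty$ is the first time at which either $L$ reaches twice its running minimum, or the total time spent in the soliton window reaches $T_0/\sqrt{|s|}$.*

*(i) For all $\tau<\tau_+$ we have $G<3G_1$, $H_\tau=-2(1-s)gH$, and*

$$|G_\tau-\mathcal P(G,H,s)|+|g-G|+|\omega-1|+\|v-\Psi(G,H,s)\|_*\le h^{N/20}.$$

*(ii) On the set of times where $G\ge|s|^{1/K}$ and $\tau\ge G^{-8}$, put $\eta=e^{-2/(5G)}+|s|^{1/2}$. There is a $C^1$ function $\tilde G$ with $|\tilde G-G|+|\tilde G-g|\le\eta G^2$ such that*

$$M'(\tilde G)\,\tilde G_\tau=2s\tilde GM(\tilde G)\,[1+O(\eta)]-2\Phi(\tilde G)\,[1+O(\eta)]. \tag{16}$$

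*The implied constants do not depend on $s$, $\psi_0$ or $\tau$.*

The admissible data form a nonempty open subset of radial $H^1$. By (9) and (12), Eq. (16) is Eq. (2) together with all its power corrections. For $0<G\le|s|^{1/K}$ the radiation term is smaller than any power of $s$, and (i) gives the other terms to any desired order in $s$.

The system (3) has the soliton $(G,H)=(0,b_0s/2)$ as an equilibrium. It is a saddle for $s>0$ and a linear center for $s<0$. For $s>0$ there is also a collapsing equilibrium $(G_*,0)$. Its leading-order decay rates are $2G_*$ and $\pi A_d^2e^{-\pi/G_*}/(2c_0G_*^3)$, in agreement with the two stable eigenvalues found in [12].

*Rigorous Verification.* We now prove the theorem.

**Modulation.** Write $v=\Psi(G,H,s)+\epsilon$, with $H$ given by (4). Determine $L,\theta,G$ by

$$\langle\epsilon,Y\rangle=0\quad\text{for}\quad Y=\Lambda Q,\ i\Lambda Q,\ i\Lambda^2Q. \tag{17}$$

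At $h=0$ the tangent vectors to the family are $\Lambda Q$, $iQ$ and $-i\xi^2Q/4$. Their matrix of scalar products with the three $Y$'s is invertible, because

$$\langle Q,\Lambda Q\rangle=0,\qquad \langle Q,\Lambda^2Q\rangle=-\|\Lambda Q\|_2^2,\qquad \langle\xi^2Q,\Lambda Q\rangle=-8c_0 .$$

The implicit function theorem gives $C^1$ parameters with the stated initial values.

Put $\mathcal K=E'(v)-E'(\Psi)$ and $\mathcal N=f(v)-f(\Psi)-f'(\Psi)\epsilon$. Then

$$\epsilon_\tau=-i\mathcal K-i\omega\epsilon-g\Lambda_s\epsilon-i\mathcal R-m, \tag{18}$$

$$m=i(\omega-1)\Psi+(g-G)\big[\Lambda_s\Psi-2(1-s)H\partial_H\Psi\big]+(G_\tau-\mathcal P)\partial_G\Psi .$$

Let $\nu=|\omega-1|+|g-G|+|G_\tau-\mathcal P|$. We measure $\epsilon$ by

$$\mathcal D=\int|\epsilon_\xi|^2+\langle\xi\rangle^{-4}|\epsilon|^2,\qquad \mathcal I=\int\frac{|\epsilon|^3}{1+|\epsilon|},\qquad \mathcal S=\mathcal D+\mathcal I .$$

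For $\xi\ge1$, Cauchy–Schwarz bounds $|\epsilon(\xi)|^2$ by $1+\int_1^\xi x^{1-d}dx$ times a multiple of the right side of (6). So that right side is equivalent to $\mathcal D$.

Split $|\epsilon|=\min(|\epsilon|,1)+(|\epsilon|-1)_+$. The first part is $O(\mathcal I^{1/3})$ in $L^3$, and the second is $O(\mathcal S^{1/2})$ in $H^1$. For $\mathcal S\le1$, the Gagliardo–Nirenberg inequality then gives

$$\|\epsilon\|_*\lesssim\mathcal S^{1/3},\qquad \int|\epsilon|^{p+1}\lesssim\mathcal S^{1.1}. \tag{19}$$

Let $\bar h=\max(|G|,|s|^{1/10})$. We work on the maximal subinterval of $[0,\tau_+)$ on which

$$\mathcal S\le h^{K_0},\qquad |H|\le(6b_0+20)\bar h^{10},\qquad G\le3G_1. \tag{20}$$

Here $K_0=K_0(d)$ is large, and $N\gg K_0$. Errors will be expressed through

$$\mathcal T=h^{-C}(\mathcal S+\delta),\qquad \mathcal B=h^{-C}(\mathcal S^{1.1}+\delta^2).$$

Note that $\mathcal T\mathcal D^{1/2}\lesssim h^2\mathcal D+\mathcal B$.

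Every nonlinear integral below is split at $\xi=5/h$.

- In the exterior, Young's inequality, (19), (P2) and (P3) bound it by $\mathcal B$.
- In the core, $\|\epsilon\|_{H^1}^2\lesssim h^{-4}\mathcal D$. Terms of degree at least $2.3$ in $\epsilon$ are therefore $O(\mathcal B)$, by Sobolev's inequality. By (P1) we may replace $\Psi$ by the exponentially localized $U_n$.

Moreover $U_n=Z+O(h^2)$ and $\partial_GU_n=\partial_GZ+O(h)$, where $Z=e^{-iG\xi^2/4}Q$ and the errors are exponentially localized.

Define $\mathcal E=E(v)-E(\Psi)-\langle E'(\Psi),\epsilon\rangle$, which is $O(\mathcal D+\mathcal B)$. Since $E(v)=H$, (P2) gives

$$|\langle E_c'(Z),\epsilon\rangle|\lesssim h^2\mathcal D^{1/2}+\mathcal T,\qquad |\langle Q,\epsilon\rangle|\lesssim h\mathcal D^{1/2}+\mathcal T. \tag{21}$$

The second bound uses $E_c'(Z)=-Q+O(h)$.

Pairing (18) with the three $Y$'s gives

$$\langle m,Y\rangle=\langle-i(L_+\epsilon_1+iL_-\epsilon_2),Y\rangle+O\big((h+\nu)\mathcal D^{1/2}+\mathcal T\big).$$

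For $Y=i\Lambda Q$, the left side is $2c_0(G_\tau-\mathcal P)+O(h\nu)$, and the main term on the right is $2\langle Q,\epsilon\rangle$. Using (21), we obtain

$$\nu\lesssim\mathcal D^{1/2}+\mathcal T,\qquad |G_\tau-\mathcal P|\lesssim h\mathcal D^{1/2}+\mathcal T. \tag{22}$$

In particular $\nu\le h^{20}$, and by (15),

$$|G_\tau|\lesssim|s|+G^{10}, \tag{23}$$

with a constant depending only on $d$. In the window this implies $G\ge-O(T_0\sqrt{|s|})$, so $h\asymp\sqrt{|s|}$ there. If $s=0$, it implies that $G$ stays positive.

**Lyapunov Functional.** Let

$$\mu=\big(1+\kappa^2(h\xi-5)_+^2\big)^{-2},\qquad \|\epsilon\|_\mu^2=\int|\epsilon_\xi|^2+\mu|\epsilon|^2,\qquad \mathcal F=\mathcal E+\tfrac12\int\mu|\epsilon|^2,$$

with $\kappa=\kappa(d)$ small. We have

$$\mathcal D\lesssim\|\epsilon\|_\mu^2\lesssim h^{-4}\mathcal D,\qquad |\mu_\xi|\le4\kappa^2h^2\xi,\qquad (\xi+h^{-1})|\mu_\xi|\lesssim\mu .$$

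Up to $O(h\mathcal D+\mathcal B)$,

$$2\mathcal F=\|\epsilon\|_\mu^2-\int Q^{p_c-1}(p_c\epsilon_1^2+\epsilon_2^2).$$

Apply (5) to $\sqrt\mu\,\epsilon$. By (17) and (21), its four scalar products are $O(h\mathcal D^{1/2}+\mathcal T)$. Hence

$$\|\epsilon\|_\mu^2\lesssim\mathcal F+\mathcal B,\qquad \mathcal F\lesssim\|\epsilon\|_\mu^2+\mathcal B. \tag{24}$$

To differentiate $\mathcal E$ we use energy conservation, so that $H^1$ regularity suffices. Write $E''=E''(\Psi)$. The symmetries give

$$E''(i\Psi)=iE'(\Psi),\qquad E''\Lambda_s\Psi=(\Lambda_s+2)E'(\Psi).$$

Combining these with (4),

$$\mathcal E_\tau=-2(1-s)g\mathcal E-\langle\epsilon,E''(W+m)\rangle-\langle\mathcal K,iE'(\Psi)\rangle,\qquad W=i\Psi+G\Lambda_s\Psi+\dot\Psi .$$

Now use $iE'(\Psi)=i\mathcal R-W$ and $\mathcal K=E''\epsilon-\mathcal N$. For the mass term, use (18) and the identity

$$\langle\mu\epsilon,i[f(v)-f(\Psi)]\rangle=\langle\mathcal N,i\mu\Psi\rangle,$$

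which follows pointwise from phase invariance. The result is

$$\begin{aligned}\mathcal F_\tau={}&-\big[2(1-s)g\mathcal E+G\langle\mathcal N,\Lambda_s\Psi\rangle\big]-\langle\epsilon,(E''+\mu)m\rangle\\
&-\langle\mathcal N,\dot\Psi+i(1-\mu)\Psi\rangle-\langle\mathcal K+\mu\epsilon,i\mathcal R\rangle\\
&+\int\mu_\xi\,\mathrm{Im}(\bar\epsilon\epsilon_\xi)+\frac12\Big(g+\frac{h_\tau}h\Big)\int\xi\mu_\xi|\epsilon|^2+sg\int\mu|\epsilon|^2 .\end{aligned} \tag{25}$$

We estimate the terms in turn.

*The bracket.* Expanding to second order in $\epsilon$ about $Q$, we find

$$2(1-s)g\mathcal E+G\langle\mathcal N,\Lambda_s\Psi\rangle=G\,\mathcal V(\epsilon)+O(h^{1.3}\mathcal D+\mathcal B).$$

By (6), (17) and (21), $\mathcal V(\epsilon)\ge c\mathcal D-O(\mathcal B)$.

*The modulation term.* Since $E_c'(Z)+Z=iG\Lambda Z+O(G^2)$, the operator $\mathcal L=E_c''(Z)+1$ satisfies

$$\mathcal L(iZ)=-G\Lambda Q+O(G^2),\qquad \mathcal L\Lambda Z=2E_c'(Z)+iG\Lambda^2Q+O(G^2),\qquad \mathcal L\partial_GZ=i\Lambda Q+O(G).$$

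The explicit terms are removed by (17) and (21). With (22),

$$|\langle\epsilon,(E''+\mu)m\rangle|\lesssim\big(h^2\nu+h|G_\tau-\mathcal P|\big)\mathcal D^{1/2}+\nu\mathcal T+\mathcal B\lesssim h^2\mathcal D+\mathcal B .$$

*The second line.* In the core, $\dot\Psi=O(h^2)$ and $\mu=1$. By (P2), the term containing $\mathcal R$ is $O(h^{-C}\delta\mathcal D^{1/2}+\mathcal B)$. The whole line is thus $O(h^2\mathcal D+\mathcal B)$.

*The third line.* This is always $O(h\|\epsilon\|_\mu^2)$. Outside the window, (23) gives $|G_\tau|\le h^2/20$ once $\varkappa$ is large. Hence $g+h_\tau/h\ge G/2$. Since $\mu_\xi\le0$, Young's inequality bounds the first two terms of the line by

$$16\kappa^2G\|\epsilon_\xi\|_2^2-\frac G8\int\xi|\mu_\xi||\epsilon|^2 .$$

Integration by parts gives

$$\int\mu|\epsilon|^2\lesssim h^{-2}\|\epsilon_\xi\|_2^2+\int\xi|\mu_\xi||\epsilon|^2 .$$

Since $|s|\le G^2/\varkappa^2$ outside the window, the last term of the line is absorbed by this negative term and by $G\mathcal V$. Here we fix first $\kappa$ small and then $\varkappa$ large.

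We conclude that

$$\mathcal F_\tau\le-cG\mathcal D+O(\mathcal B)\ \text{ outside the window},\qquad \mathcal F_\tau\lesssim h\|\epsilon\|_\mu^2+\mathcal B\ \text{ inside it}. \tag{26}$$

It remains to control $\mathcal I$, because the rescaled mass is unbounded when $s>0$. Let $\vartheta(x)=x^3/(1+x)$. The gradient $\Theta$ of $\vartheta(|\epsilon|)$ with respect to $\epsilon$ is Lipschitz and parallel to $\epsilon$, and $|\Theta|\lesssim\min(|\epsilon|,|\epsilon|^2)$. Pair (18) with $\Theta$, after the usual regularization.

- The phase term vanishes.
- The term $\mathcal K$ contributes $O(\mathcal D+\mathcal B)$.
- The forcing contributes $O(\|\epsilon\|_3^2\|i\mathcal R+m\|_3)$, which is $O(\mathcal B)$ by (19) and (22).
- The dilation contributes $g\int(d\,\vartheta-\sigma^{-1}|\epsilon|\vartheta')$. Where $|\epsilon|\le1$ we have $|\epsilon|\vartheta'\ge\frac52\vartheta$, so the integrand is at most $-\vartheta/5$. The region $|\epsilon|>1$ contributes $O(\mathcal B)$, by (19).

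Therefore $\mathcal I_\tau\le-\frac16G\mathcal I+O(\mathcal D+\mathcal B)$ outside the window, and $\mathcal I_\tau\lesssim h\mathcal I+\mathcal D+\mathcal B$ inside it.

Put $\mathcal W=\mathcal F+h^2\mathcal I$. For $K_0$ large, the part $h^{-C}\mathcal S^{1.1}$ of $\mathcal B$ is at most $h^{10}\mathcal S$ and can be absorbed. From (24) and (26) we obtain

$$h^2\mathcal S\lesssim\mathcal W+h^{-C}\delta^2,\qquad \mathcal W_\tau\le h^{-C}\delta^2+\begin{cases}-ch^5\mathcal W&\text{outside the window},\\ O(h)\,\mathcal W&\text{inside it}.\end{cases} \tag{27}$$

**Closing the Estimates.** Let $y=\mathcal W/\bar h^N$, so that $y(0)\le1$.

Outside the window, $y$ decreases whenever $y\ge1$. Indeed $\delta\le h^N$, and by (23) the ratio $|\bar h_\tau|/\bar h$ is either zero or $O(h^9)$.

Inside the window, $\bar h$ is constant and $y_\tau\lesssim h(|y|+1)$. The integral of $h$ over the time spent there is bounded in terms of $T_0$.

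Hence $y\lesssim1$. Since $\bar h\le h^{1/5}$, we get $\mathcal S\lesssim h^{N/5-2}$. This improves the first bound in (20). With (19) and (22) it gives the estimate in (i).

For the second bound, write $H=\lambda H(0)$ with $\lambda=(L/L(0))^{2-2s}$. We have $|H(0)|\le(b_0+1)|s|+2G(0)^{10}$. By the definition of $\tau_+$, $\lambda$ never exceeds $5$ times an earlier value. While $G\ge|s|^{1/10}$, (23) shows that $\lambda/G^{10}$ decreases. Thus $\lambda G(0)^{10}\le5\bar h^{10}$, and so $|H|\le(5b_0+15)\bar h^{10}$.

The third bound in (20) will follow from (ii).

**Exponentially Small Flux.** Fix a time as in (ii), with $K\ge16$, and put $\delta_0=e^{-2/G}+|s|$. Over the preceding interval of length $2G^{-7}$, (23) shows that $G$ varies by $O(G^3)$. So $\delta_0$ varies by a factor $1+O(G)$.

On the second half of this interval, $|H|\le\exp(-G^{-6})$ by (4). Integrating (27) over that half, and using (22), gives

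$$\|\epsilon\|_\mu+\nu+|G_\tau|\le G^{-C}\delta_0. \tag{28}$$

This is the decisive estimate. Since $2>\pi/2$, the term $e^{-2/G}$ is exponentially smaller than the outgoing wave (13).

Define $\tilde G$ by $M(\tilde G)=\int\mu|v|^2$. The right side equals $M(G)+O(G^{-C}\delta_0)$, and $M'\asymp G$. Hence $\tilde G-G$ and $\tilde G-g$ are $O(G^{-C}\delta_0)$.

Equation (4) gives the exact balance

$$\frac{d}{d\tau}M(\tilde G)=2sgM(\tilde G)+\int\mu_\xi\Big[2\,\mathrm{Im}(\bar vv_\xi)+\Big(g+\frac{h_\tau}h\Big)\xi|v|^2\Big].$$

On the support of $\mu_\xi$ we have $\rho\ge3$. There $v=\alpha\phi+O(G^{-C}\delta_0)$ in the norm $\|\cdot\|_\mu$. By the definition of $\Phi$,

$$\xi^{d-1}\alpha^2\big[2\,\mathrm{Im}(\bar\phi\phi_\xi)+G\xi|\phi|^2\big]=2\Phi(G).$$

Since $\mu$ decreases from $1$ to $0$, (13) and (28) give

$$\frac{d}{d\tau}M(\tilde G)=2sgM(\tilde G)-2\Phi(G)+O\Big(G^{-C}\delta_0\big(e^{-\pi/(2G)}+\delta_0\big)\Big).$$

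Now $2-\pi/2>2/5$ and $|s|^{1/2}\le G^{K/2}$. For $K$ large, the error is therefore $O(\eta(|s|G+\Phi))$. By (12) we may replace $G$ and $g$ by $\tilde G$ with the same accuracy. This proves (ii).

Finally, choose $s_1$ so small that $|s|GM\ll\Phi$ and $G\ge|s|^{1/K}$ on $[G_1,3G_1]$. By (23), rising to $2G_1$ takes much longer than $G_1^{-8}$. Above that level (16) applies and makes $\tilde G$ decrease. So $G$ never reaches $3G_1$.

All the bounds in (20) are now improved. On bounded $\tau$-intervals $L$ stays positive and $\|v_\xi\|_2$ stays bounded, so the $H^1$ solution persists up to $\tau_+$. ∎

*Onset and Arrest of Collapse.* We take $N\ge\max(N_0,40K)$ and $T_0$ large. Then (i) and (15) give

$$2c_0G_\tau=b_0s-2H+O\big(h(|s|+|H|)\big)\qquad\text{for } G\le3|s|^{1/K}. \tag{29}$$

By (12), the equation $|s|GM(G)=\Phi(G)$ has a unique small root $G_*$, and $G_*\sim\pi/\log(1/|s|)$. For $s\le0$ define

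$$J_s(G)=\int_G^{G_1}\frac{xM'(x)\,dx}{2\Phi(x)+2|s|xM(x)} .$$

**Corollary 1 (onset).** *Fix $\kappa_1>0$ and let $s>0$ be small. Suppose in addition that $G_{\rm in}\ge\kappa_1\sqrt s$ and $H_{\rm in}\le b_0s/2$. Then $\tau_+=\infty$, the solution blows up at a finite time $T$, and for $t$ near $T$,*

$$L^2=2\big[G_*+O(s^{1/8})\big](T-t).$$

Since $\kappa_1$ is arbitrary, this includes data on the outgoing branch of the saddle in (3), as close to it as we like on the scale $\sqrt s$.

*Proof.* Suppose first that $G_{\rm in}\le2s^{1/K}$. By (29), $G_\tau\ge-O(hs)$. So $G$ stays above $G_{\rm in}/2$ for a time $1/G_{\rm in}$, during which $H$ falls below $b_0s/3$. After that $G_\tau\gtrsim s$ until $G=3s^{1/K}$. The window is left within a time $O(s^{-1/2})$, which fixes $T_0$, and (ii) then applies.

If instead $G_{\rm in}>2s^{1/K}$, then (23) shows that (ii) applies from $\tau=2G_{\rm in}^{-8}$.

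In both cases the condition $\tau\ge G^{-8}$ persists, because $(G^{-8})_\tau=O(G)$. Near $G_*$ we have $\eta\lesssim s^{2/(5\pi)}\ll s^{1/8}$. By (12) and (16), $\tilde G$ therefore moves into the interval $|\tilde G-G_*|\le s^{1/8}$ and stays there. Integrating $(L^2)_t=-2g$ completes the proof. ∎

**Corollary 2 (arrest).** *Fix $0<G_{\rm in}\le G_1$ and a radial $\psi_0\in H^1$ with $\|\psi_0-\Psi^0_{G_{\rm in}}\|_*<G_{\rm in}^N$. As $s\uparrow0$, the solution focuses to a width $L_{\min}$ and then expands to $2L_{\min}$, where*

$$\log\frac1{L_{\min}}=J_s(0)+O(|s|^{-1+2/K})\ \sim\ \frac{\pi^2c_0}{b_0\,|s|\log^2|s|}. \tag{30}$$

*Proof.* The theorem applies with $H_{\rm in}=0$. After a bounded transient, (16) drives $\tilde G$ down to $2|s|^{1/K}$. We integrate $d\log(1/L)=g\,d\tau$ in the variable $\tilde G$.

The error made in this stage is $O(|s|^{-7/8})$. To see this, put $q=2/(5\pi)>1/8$ and use $\Phi+|s|x\gtrsim e^{-2/(5x)}(|s|x)^{1-q}$.

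By the end of this stage $H=o(s^2)$. Equation (29) then gives $G_\tau\sim b_0s/(2c_0)$. So $G$ crosses zero, and $L$ doubles after a time $O(|s|^{-1/2})$ in the window. This second stage contributes $O(|s|^{-1+2/K})$ both to $\log(1/L_{\min})$ and to $J_s(0)$.

Finally, fix a small $\varepsilon>0$. The factor $[1+\Phi/(|s|xM)]^{-1}$ tends to $1$ for $x<(1-\varepsilon)G_*$. For $x>(1+\varepsilon)G_*$ it is bounded by a positive power of $|s|$. Hence

$$J_s(0)\sim\frac{M(G_*)-b_0}{2b_0|s|}\sim\frac{c_0G_*^2}{b_0|s|}.\qquad∎$$

For $d=1$ we have $c_0/b_0=\pi^2/128$, and (30) reads

$$\log\frac1{L_{\min}}\sim\frac{\pi^4}{32\,(2-\sigma)\log^2(2-\sigma)} .$$

The conservation laws alone give only the upper bound $O(1/|s|)$. The extra factor $\log^{-2}|s|$ arises because the core sheds most of its excess mass before the subcritical power takes effect. Other ways of passing the singularity are discussed in [14].

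At $s=0$ the same integration gives $\log(1/L)=J_0(\tilde G)[1+O(\eta)]$, with $J_0\asymp\tilde G^4e^{\pi/\tilde G}$. Also $(L^2/2\tilde G)_t=-1+O(\eta)$, so $T$ is finite. If $\hat G(t)$ is defined by $2J_0(\hat G)=|\log(T-t)|$, it follows that

$$L^2=2\hat G(t)\,(T-t)\big[1+O(|\log(T-t)|^{-1/8})\big].$$

The leading term $\hat G\sim\pi/\log|\log(T-t)|$ is the log-log law.

*Conclusions.* The equation for the blowup rate proposed in [2] is the restriction to $H=0$ of a planar system, and this system governs open sets of NLS solutions near the critical power. Its algebraic terms hold to every order, and its radiation term holds with exponentially small relative error. One estimate covers the departure from the soliton, self-similar collapse, and subcritical arrest.

We have treated radial solutions on the whole space in integer dimensions. The finite-domain and fractional-dimension formulas of [2] remain formal. In the subcritical case we stop once the width has doubled. It would be interesting to follow the subsequent breathing, in which radiation emitted earlier may interact with the core again.

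---

**References**

[1] C. Sulem and P.-L. Sulem, *The Nonlinear Schrödinger Equation* (Springer, 1999); G. Fibich, *The Nonlinear Schrödinger Equation* (Springer, 2015).

[2] S. J. Chapman, M. Kavousanakis, I. G. Kevrekidis and P. G. Kevrekidis, arXiv:2008.08968.

[3] G. M. Fraiman, Sov. Phys. JETP **61**, 228 (1985); M. J. Landman, G. C. Papanicolaou, C. Sulem and P.-L. Sulem, Phys. Rev. A **38**, 3837 (1988); B. J. LeMesurier, G. C. Papanicolaou, C. Sulem and P.-L. Sulem, Physica D **32**, 210 (1988).

[4] V. M. Malkin, Physica D **64**, 251 (1993); G. Fibich and G. Papanicolaou, SIAM J. Appl. Math. **60**, 183 (1999).

[5] P. M. Lushnikov, S. A. Dyachenko and N. Vladimirova, Phys. Rev. A **88**, 013845 (2013).

[6] G. Perelman, Ann. Henri Poincaré **2**, 605 (2001).

[7] F. Merle and P. Raphaël, Ann. of Math. **161**, 157 (2005).

[8] F. Merle and P. Raphaël, J. Amer. Math. Soc. **19**, 37 (2006).

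[9] B. Kwak and S. Kwon, arXiv:2602.21968.

[10] F. Merle, P. Raphaël and J. Szeftel, Geom. Funct. Anal. **20**, 1028 (2010).

[11] Y. Bahri, Y. Martel and P. Raphaël, arXiv:1911.11457.

[12] Z. Li, arXiv:2507.11248 and arXiv:2507.11259.

[13] S. Cuccagna and M. Maeda, arXiv:1809.06584.

[14] G. Fibich and M. Klein, arXiv:1103.1962.

[15] P. Raphaël and J. Szeftel, J. Amer. Math. Soc. **24**, 471 (2011).

[16] M. I. Weinstein, SIAM J. Math. Anal. **16**, 472 (1985); M. K. Kwong, Arch. Rational Mech. Anal. **105**, 243 (1989); S.-M. Chang, S. Gustafson, K. Nakanishi and T.-P. Tsai, SIAM J. Math. Anal. **39**, 1070 (2007).

[17] G. Fibich, F. Merle and P. Raphaël, Physica D **220**, 1 (2006); see also K. Yang, S. Roudenko and Y. Zhao, arXiv:1712.07647.

[18] F. W. J. Olver, *Asymptotics and Special Functions* (Academic Press, 1974), Ch. 6; *NIST Digital Library of Mathematical Functions*, Ch. 13.
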